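\documentclass[11pt,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmi}{Theorem}
\newtheorem{crli}[thmi]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bn}{\mathbf{N}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\br}{\mathbf{R}}
\newcommand{\bt}{\mathbf{T}}
\newcommand{\ul}{\mathfrak{u}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Var}{Var}

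\begin{document}

\title[Weak containment rigidity for mixing actions]{Almost equivariant maps and weak containment rigidity for mixing actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A distal action is a factor of every strongly ergodic action which weakly contains it. We prove that this rigidity is not confined to distal actions. For example, if $\Lambda$ is a cocompact lattice in $\SL_3(\br)$, then the mixing action of $\SL_3(\bz)$ on $\SL_3(\br)/\Lambda$ is a factor of every ergodic action which weakly contains it, and of an open dense set of ergodic actions.

We deduce this from a stability theorem which covers every $C^1$ action of a higher rank lattice on a closed manifold: an almost equivariant measurable map from an ergodic action to the manifold is close in measure to an equivariant one. As a consequence, we determine when such a smooth action is weakly contained in a given ergodic action.
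\end{abstract}

\maketitle

\section*{Introduction}

Weak containment, introduced by Kechris in \cite{Ke}, compares probability measure preserving (pmp) actions of a countable group $\Gamma$ by looking at finitely many sets and group elements at a time. An action on $(X,\mu)$ is \textit{weakly contained} in an action on $(Y,\nu)$, written $X\prec Y$, if for all measurable sets $A_1,\ldots,A_k\subset X$, every finite $F\subset\Gamma$ and every $\eps>0$, there are $B_1,\ldots,B_k\subset Y$ with
\[|\mu(A_i\cap\gamma A_j)-\nu(B_i\cap\gamma B_j)|<\eps\qquad (i,j\leq k,\ \gamma\in F).\]
If also $Y\prec X$, the actions are \textit{weakly equivalent}. Every factor of $Y$ is weakly contained in $Y$. The converse fails badly: a Bernoulli shift is weakly contained in every free action \cite{AW}.

Some actions, however, can only be approximated by being present as factors. Ab\'ert and Elek proved in \cite{AE} that a finite action which is weakly contained in a strongly ergodic action $Y$ is a factor of $Y$, and they deduced that weakly equivalent strongly ergodic profinite actions are isomorphic. Ioana and Tucker-Drob \cite{ITD} extended the first statement to all measure distal actions. Ibarluc\'ia and Tsankov \cite{IT} did the same for the second, by showing that the distal factor of a strongly ergodic action lies in the model-theoretic algebraic closure of the empty set. See \cite[Section 6]{BK} for a survey.

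These results say nothing about a weakly mixing action, whose distal factor is trivial, and they leave open whether such rigidity occurs beyond distal actions at all. As far as we know, no non-distal example was known for any group. We will show that there are mixing ones.

By a \textit{higher rank group} we mean the group $G$ of real points of a connected, simply connected, semisimple algebraic $\br$-group whose almost $\br$-simple factors all have real rank at least $2$. We call it \textit{simple} if there is only one factor, as for $\SL_m(\br)$ with $m\geq3$. A \textit{higher rank lattice} is a lattice in a higher rank group. It has property (T), so its ergodic actions are strongly ergodic.

\begin{thmi}\label{thma}
Let $\Gamma$ and $\Lambda$ be lattices in a simple higher rank group $G$, and let $\Gamma$ act on $G/\Lambda$ with its Haar measure.
\begin{enumerate}
\item If no conjugate of $\Lambda$ is commensurable with $\Gamma$, then $G/\Lambda$ is a factor of every ergodic action of $\Gamma$ which weakly contains it.
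\item For any $\Lambda$, the action on $G/\Lambda$ is a factor of every weakly mixing action which weakly contains it. The same holds for the action of $\SL_m(\bz)$ on $\bt^m$, $m\geq3$.
\end{enumerate}
\end{thmi}

The actions on $G/\Lambda$ are mixing by the Howe--Moore theorem. Since $G$ has both cocompact and non-cocompact lattices \cite{Mo}, every $\Gamma$ admits a $\Lambda$ as in (1). We obtain the following counterpart of the classification of Ab\'ert and Elek.

\begin{crli}\label{crla}
Let $\Gamma,\Lambda,\Lambda'$ be lattices in a simple higher rank group $G$. As actions of $\Gamma$, we have $G/\Lambda\prec G/\Lambda'$ if and only if $\Lambda$ contains a conjugate of $\Lambda'$. The two actions are weakly equivalent if and only if $\Lambda$ and $\Lambda'$ are conjugate.
\end{crli}

By a theorem of del Junco \cite{dJ}, the generic action of $\bz$ is disjoint from any given ergodic action. For higher rank lattices this fails even when the given action is mixing.

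\begin{crli}\label{crlb}
In the situation of Theorem \ref{thma}(1), the actions having $G/\Lambda$ as a factor form an open dense subset of the space of ergodic actions of $\Gamma$ on $[0,1]$, with the weak topology.
\end{crli}

We also see that the theorem of Ibarluc\'ia and Tsankov has no converse.

\begin{crli}\label{crlc}
Let $\Gamma$ and $\Lambda$ be lattices in a simple higher rank group $G$. In the measure algebra of the $\Gamma$-action on $G/\Lambda$, every element is algebraic over the empty set, although the distal factor is trivial.
\end{crli}

\subsection*{Almost equivariant maps}

The mechanism behind Theorem \ref{thma} does not use homogeneity. Let us call \textit{$\Gamma$-manifold} a connected complete Riemannian manifold $M$ without boundary, on which $\Gamma$ acts by $C^1$ diffeomorphisms, each with bounded derivative. This includes every $C^1$ action on a closed connected manifold. We write $d$ for the minimum of $1$ and the Riemannian distance, and we fix a finite symmetric generating set $S\subset\Gamma$ containing the identity $e$.

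\begin{thmi}\label{thmb}
Let $\Gamma$ be a higher rank lattice and let $M$ be a $\Gamma$-manifold. There is $p>0$, and for every compact $Q\subset M$ there are $\delta,C>0$, such that the following holds. Let $(Y,\nu)$ be an ergodic pmp action and let $f:Y\to M$ be measurable, with $\nu(f^{-1}(Q))\geq3/4$ and
\[\eps:=\int_Y\max_{s\in S}d\big(f(sy),sf(y)\big)^p\,d\nu(y)\leq\delta.\]
Then there is an equivariant measurable map $f':Y\to M$ with $\int_Y d(f,f')^p\,d\nu\leq C\eps$.
\end{thmi}

The constants do not depend on $Y$, and $f$ may be arbitrary on a set of small measure. The latter point separates the theorem from the local rigidity theorems of Fisher and Margulis \cite{FM1,FM3}, where perturbations are uniformly small. Taking $Y=M$ closed and $f$ the identity, we get a measurable form of structural stability: any action on $M$ which preserves an ergodic probability measure, and whose generators are close in measure to the given ones, is measurably semiconjugate to the given action. Theorem \ref{thmb} also tells us exactly when a smooth action is weakly contained in an ergodic one.

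\begin{thmi}\label{thmc}
Let $\Gamma$ be a higher rank lattice, let $\mu$ be an ergodic invariant probability measure on a $\Gamma$-manifold $M$, and let $(Y,\nu)$ be an ergodic pmp action. Then $(M,\mu)\prec Y$ if and only if $\mu$ is a weak limit of measures $f_*\nu$, with $f:Y\to M$ measurable and equivariant.
\end{thmi}

Theorem \ref{thma} follows from this and the classification of invariant measures.

The proof of Theorem \ref{thmb} alternates two corrections. The first is a majority vote, which uses property (T) to make the large errors of $f$ rare. The idea of smoothing with a Kazhdan averaging operator and then rounding comes from the work of Kun \cite{Ku} and Kun and Thom \cite{KT} on sofic approximations, and we apply property (T) to connection probabilities in the manner of Ioana, Kechris and Tsankov \cite{IKT}. The additional difficulty is that being close in $M$ is not a transitive relation. The second correction reduces the typical error. In an ultraproduct, the rescaled errors become an affine cocycle. The first correction makes this cocycle integrable, so that cocycle superrigidity applies. The scheme of obtaining one improvement from an ultraproduct and then iterating it was used by Fisher and Margulis in \cite{FM2}.

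\section{Ultraproducts and Kazhdan groups}

In this section we collect the known results that we need. All probability spaces other than ultraproducts are standard, possibly finite, and equivariance is understood almost everywhere.

\subsection{Ultraproducts of actions}

Let $\ul$ be a non-principal ultrafilter on $\bn$. The ultraproduct $(Y_\ul,\nu_\ul)$ of a sequence of pmp actions $(Y_n,\nu_n)$ consists of the classes $y=[y_n]_\ul$ of sequences, with the diagonal action and the Loeb measure. We have $\nu_\ul([A_n]_\ul)=\lim_\ul\nu_n(A_n)$, and up to a null set every measurable set has the form $[A_n]_\ul$. We refer to \cite{CKT} and \cite{Ca} for the construction and for the next statement.

\begin{prop}\label{prop:weakfact}
Let $X$ be an ergodic pmp action. Then $X\prec Y_\ul$ if and only if there is an equivariant measure preserving map $Y_\ul\to X$. If $Y_n=Y$ for all $n$, this is equivalent to $X\prec Y$.
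\end{prop}

Given measurable maps $f_n$ on $Y_n$, we write $\lim_\ul f_n$ for the map $[y_n]_\ul\mapsto\lim_\ul f_n(y_n)$. If the $f_n$ are non-negative and $f=\lim_\ul f_n$, with values in $[0,\infty]$, then the evident inclusions of sets give
\begin{equation}\label{eq:tails}
\nu_\ul(f>t)\leq\lim_\ul\nu_n(f_n>t)\leq\nu_\ul(f\geq t).
\end{equation}
If the $f_n$ take values in a closed set $Z\subset\br^N$ and $f=\lim_\ul f_n$ exists almost everywhere, then $f$ is measurable and its law is the weak limit along $\ul$ of the laws of the $f_n$. Conversely, every measurable $f:Y_\ul\to Z$ is almost everywhere of this form. For $Z=\br^N$ this is Loeb's lifting theorem \cite{Lo}, and in general we compose with a Borel nearest point projection. We call $(f_n)_n$ a \textbf{lift} of $f$.

\subsection{Property (T)}

Let $\Gamma$ have property (T), see \cite{BHV}, and let $S$ be as in the introduction. There is $\kappa\in(0,1]$ such that, in every orthogonal representation $\pi$, every vector $\xi$ orthogonal to the invariant vectors satisfies $\max_{s\in S}\|\pi(s)\xi-\xi\|\geq\kappa\|\xi\|$. Since $e\in S$, the parallelogram identity gives $\theta<1$, independent of $\pi$, such that for these vectors
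\begin{equation}\label{eq:gap}
\|P^k\xi\|\leq\theta^k\|\xi\|,\quad\text{ where }P:=\frac1{|S|}\sum_{s\in S}\pi(s).
\end{equation}
For every ergodic pmp action $Y$ and every real $u\in L^2(Y)$, we have
\begin{equation}\label{eq:poincare}
\Var(u)\leq\kappa^{-2}\max_{s\in S}\|u\circ s-u\|_2^2.
\end{equation}
Applying this to indicator functions, we see that an ultraproduct of ergodic actions of $\Gamma$ is ergodic.

\subsection{Affine cocycles}

A measurable cocycle $\alpha$ on $\Gamma\times Y$ with values in a matrix group is \textbf{integrable} if $\log^+\|\alpha(\gamma,\cdot)\|\in L^1(Y)$ for every $\gamma$. We view the affine group $\Aff(\br^m)$ as an algebraic subgroup of $\GL_{m+1}(\br)$. We use Zimmer's cocycle superrigidity theorem \cite{Zi} in the following form.

\begin{thm}[Fisher--Margulis, {\cite[Theorem 1.4]{FM1}}]\label{thm:FM}
Let $\Gamma$ be a lattice in a higher rank group $G$, let $Y$ be an ergodic pmp action, let $H$ be a real linear algebraic group and let $\alpha:\Gamma\times Y\to H$ be an integrable cocycle. Then
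\[\alpha(\gamma,y)=\phi(\gamma y)\,\pi(\gamma)\,c(\gamma,y)\,\phi(y)^{-1},\]
where $\phi:Y\to H$ is measurable, $\pi:G\to H$ is a continuous homomorphism, and $c$ is a cocycle with values in a compact subgroup which centralizes $\pi(G)$.
\end{thm}

\begin{prop}\label{prop:section}
Let $\Gamma$ be a higher rank lattice, let $Y$ be an ergodic pmp action and let $\alpha:\Gamma\times Y\to\Aff(\br^m)$ be an integrable cocycle. Then there is a measurable $v:Y\to\br^m$ with $v(\gamma y)=\alpha(\gamma,y)v(y)$. This remains true if $Y$ is an ultraproduct of ergodic actions.
\end{prop}
\begin{proof}
The cocycle is defined on the factor generated by the countably many functions $y\mapsto\alpha(\gamma,\gamma'y)$. This factor is standard and ergodic, so we may assume that $Y$ is standard. Apply Theorem \ref{thm:FM}. By complete reducibility on $\br^{m+1}$, the group $\pi(G)$ fixes a point of the affine space $\br^m$. Its fixed points form an affine subspace preserved by the compact group. Averaging over the latter, we find a point $v_0$ fixed by both groups, and we put $v(y):=\phi(y)v_0$.
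\end{proof}

\section{Correcting almost equivariant maps}

In this section we prove Theorem \ref{thmb}. We fix a higher rank lattice $\Gamma$ and a $\Gamma$-manifold $M$. Of $\Gamma$ we use only property (T) and Proposition \ref{prop:section}.

\subsection{Avoiding a small set}

We first show that an orbit can be locally rearranged so as to go around most of a given small set. The manifold plays no role here.

\begin{dfn}
Let $Y$ be a pmp action and let $W\subset Y$ be measurable. For $y\in Y$, $l\in\bn$ and $g,h\in\Gamma$, we write $g\sim_y^lh$ if $g=h$, or if there is a sequence $g=g_0,g_1,\ldots,g_j=h$ with $j\leq l$, $g_{i+1}\in Sg_i$ for $i<j$ and $g_iy\notin W$ for $i\leq j$. We call such a sequence a \textbf{good path}.
\end{dfn}

These relations are reflexive, symmetric and increasing in $l$. Moreover:
\begin{itemize}
\item[(a)] if $g\sim^l_yg'$ and $g'\sim^l_yg''$, then $g\sim^{2l}_yg''$;
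\item[(b)] $g\sim^l_{\gamma y}h$ if and only if $g\gamma\sim^l_yh\gamma$;
\item[(c)] if $S^Ry\cap W=\emptyset$ and $l\geq2R$, then $g\sim^l_yh$ for all $g,h\in S^R$.
\end{itemize}

\begin{prop}\label{prop:avoid}
There are $\eps_0>0$ and an integer $K\geq1$ with the following property. For every ergodic pmp action $(Y,\nu)$ and every $W\subset Y$ with $\nu(W)\leq\eps_0$, there is a measurable $w:Y\to S^K$ such that
\begin{enumerate}
\item $\nu(w\neq e)\leq K\nu(W)$,
\item outside a set of measure at most $\nu(W)/2$, we have $w(y)\sim^K_yw(sy)s$ for all $s\in S$.
\end{enumerate}
\end{prop}

We begin by finding a length at which the relation is usually transitive.

\begin{lem}\label{lem:scale}
For every $R\geq1$ there is $\ell(R)$ such that, for all $Y$ and $W$, there is $l\in[2R,\ell(R)]$ with
\[\nu\{y:\ \sim_y^l\text{ is not transitive on }S^R\}\leq\nu(W)/R.\]
\end{lem}
\begin{proof}
Put $J:=R|S^R|^3$ and $l_j:=2^{j+1}R$ for $0\leq j\leq J$. For fixed $y$, the restrictions of $\sim_y^{l_j}$ to $S^R$ increase with $j$, so they change at most $|S^R|^2$ times. If there is no change between $j$ and $j+1$, then the $j$-th one is transitive by (a). By (c), all of them are transitive outside a set of measure at most $|S^R|\nu(W)$. So the measures of the exceptional sets for $l_0,\ldots,l_{J-1}$ add up to at most $|S^R|^3\nu(W)$, and one of them is at most $\nu(W)/R$.
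\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:avoid}]
Put $\eta:=\kappa^2/(2000|S|)$, choose $k\geq1$ with $16\theta^{2k}/\kappa^2<\eta$, and put $\eps_0:=1/(20|S^k|)$. Let $\omega$ be the law of a product of $k$ independent uniform elements of $S$, and let $\omega_s$ be its image under $g\mapsto gs$.

Suppose that for each $n$ the statement with $K=n$ fails for some $(Y_n,W_n)$. Then $\beta_n:=\nu_n(W_n)>0$, since otherwise $w=e$ works. Discarding finitely many $n$, choose $R_n\to\infty$ with $\ell(R_n)\leq n$, and let $l_n\leq n$ be given by Lemma \ref{lem:scale}. On $Y_n$ we write $\sim_y$ for $\sim_y^{l_n}$. Outside a set $Z_n$ of measure at most $\beta_n/R_n$, this is an equivalence relation on $S^{R_n}$. Sums over $C$ below run over its classes.

\smallskip
\textit{Step 1: smoothing.} Put $\psi_n(g):=\nu_n\{y:g\not\sim_ye\}/\beta_n$. If $g\in S^j$ and $j\leq l_n$, then $\psi_n(g)\leq j+1$, as we see from a fixed path from $e$ to $g$. Hence $\psi:=\lim_\ul\psi_n$ is finite, $\psi(e)=0$ and $\psi\leq2$ on $S$. By (b), we have $\nu_n\{y:g\not\sim_yh\}=\beta_n\psi_n(gh^{-1})$, and in particular $\psi$ is symmetric.

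Let $c:\Gamma\to\br$ be finitely supported with sum zero. For large $n$ and $y\notin Z_n$,
\[\sum_Cc(C)^2=\sum_{g\sim_yh}c(g)c(h)=-\sum_{g\not\sim_yh}c(g)c(h).\]
Since $\nu_n(Z_n)/\beta_n\to0$, integration gives
\begin{equation}\label{eq:cnd}
\lim_\ul\frac1{\beta_n}\int_{Y_n\setminus Z_n}\sum_Cc(C)^2\,d\nu_n=-\sum_{g,h}c(g)c(h)\psi(gh^{-1}).
\end{equation}
So $\psi$ is conditionally of negative type. By the Delorme--Guichardet theorem \cite[Sections 2.10 and 2.12]{BHV}, we have $\psi(g)=\|\pi(g)\xi-\xi\|^2$ for an orthogonal representation $\pi$ and a vector $\xi$, which we take orthogonal to the invariant vectors. Then $\|\xi\|^2\leq2/\kappa^2$, and the right hand side of \eqref{eq:cnd} equals $2\|\sum_gc(g)\pi(g^{-1})\xi\|^2$. For $c=\omega-\omega_s$ this is
\[2\|P^k\xi-\pi(s^{-1})P^k\xi\|^2\leq16\theta^{2k}/\kappa^2<\eta,\]
by \eqref{eq:gap}. We can therefore fix $n\geq\max(k,|S^k|)$ with $R_n\geq k+1$ such that, dropping the index $n$,
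\begin{equation}\label{eq:energy}
\nu(Z)\leq\eta\beta\quad\text{ and }\quad\int_{Y\setminus Z}\Delta_s\,d\nu\leq\eta\beta\ \text{ for all }s\in S,
\end{equation}
where $\Delta_s(y):=\sum_C(\omega(C)-\omega_s(C))^2$.

\smallskip
\textit{Step 2: there is usually a majority.} Define
\[a_y(g):=\omega\{h:h\sim_yg\},\qquad u(y):=\Big(\sum_g\omega(g)a_y(g)\Big)^{1/2}\in[0,1].\]
For $y\notin Z$ we have $u(y)^2=\sum_C\omega(C)^2$ and, by (b), $u(sy)^2=\sum_C\omega_s(C)^2$. Hence $|u(sy)-u(y)|^2\leq\Delta_s(y)$ outside $Z$. By \eqref{eq:poincare} and \eqref{eq:energy}, we get $\Var(u)\leq2\eta\beta/\kappa^2$. By (c), $u=1$ outside a set of measure at most $|S^k|\beta\leq1/20$, so the mean of $u$ is at least $0.95$. Chebyshev's inequality gives
\[\nu(u<0.9)\leq800\eta\beta/\kappa^2.\]

\smallskip
\textit{Step 3: the vote.} Order $S^k$ starting with $e$, and let $w(y)$ be the first element of $S^k$ which maximizes $a_y$. Then $a_y(w(y))\geq u(y)^2$ for every $y$. If $S^ky\cap W=\emptyset$ then $w(y)=e$, so (1) holds with $K=n$.

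Suppose that $y\notin Z$ and that $u(sy)\geq0.9$ and $\Delta_s(y)\leq1/3$ for all $s\in S$. This excludes a set of measure at most
\[\eta\beta+800|S|\eta\beta/\kappa^2+3|S|\eta\beta\leq\beta/2.\]
Let $C$ and $C'$ be the $\sim_y$-classes of $w(y)$ and $w(sy)s$. Then $\omega(C)\geq0.81$ and, by (b), $\omega_s(C')=a_{sy}(w(sy))\geq0.81$. If $C\neq C'$, then $\omega_s(C)\leq0.19$ and $\Delta_s(y)\geq0.62^2>1/3$. Thus $C=C'$. So (2) also holds with $K=n$, a contradiction.
\end{proof}

\subsection{Large errors}

Fix $L\geq1$ such that every $s\in S$ is $L$-Lipschitz on $(M,d)$. The \textbf{defect} of a measurable map $f:Y\to M$ is the function
\[D_f(y):=\max_{s\in S}d\big(f(sy),sf(y)\big).\]
With $K$ and $\eps_0$ as in Proposition \ref{prop:avoid}, we put
\[A:=2KL^{2K+1},\qquad\eps_1:=\min\Big(\eps_0,\frac1{40K|S|}\Big),\]
and we choose $q\in(0,1]$ so small that $A^{2q}\leq3/2$ and $L^q-1\leq\kappa/4$. We measure defects and distances by
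\[E(f):=\|D_f^q\|_2,\qquad\rho(f,f'):=\|d(f,f')^q\|_2.\]
Both are at most $1$, and $\rho$ satisfies the triangle inequality.

The next proposition turns a bound on the typical defect into a bound on its whole distribution.

\begin{prop}\label{prop:tails}
Let $(Y,\nu)$ be ergodic, let $f:Y\to M$ be measurable and let $r>0$ satisfy $\nu(D_f>r)\leq\eps_1$. Then there is a measurable $\tilde f:Y\to M$ such that $\nu(\tilde f\neq f)\leq1/20$ and
\[\nu(D_{\tilde f}>A^ir)\leq2^{-i}\quad\text{ for all }i\geq0.\]
In particular $E(\tilde f)\leq3r^q$.
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:avoid} to $W:=\{D_f>r\}$. Write $F_y(g):=g^{-1}f(gy)$ and put $f_1(y):=F_y(w(y))$. Then $f_1=f$ wherever $w=e$, and $s^{-1}f_1(sy)=F_y(w(sy)s)$.

A good path of length at most $K$ starting at $w(y)$ stays in $S^{2K}$. If $g$ and $tg$ are consecutive elements of it, then $d(f(tgy),tf(gy))\leq r$, and applying $(tg)^{-1}$ we get $d(F_y(tg),F_y(g))\leq L^{2K}r$. Hence $w(y)\sim_y^Kw(sy)s$ implies $d(f_1(sy),sf_1(y))\leq KL^{2K+1}r$. We conclude that
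\[\nu(f_1\neq f)\leq K\nu(W)\quad\text{ and }\quad\nu(D_{f_1}>Ar)\leq\nu(W)/2.\]

Repeating the construction, we obtain maps $f=f_0,f_1,f_2,\ldots$ with
\[\nu(D_{f_i}>A^ir)\leq2^{-i}\eps_1,\qquad\nu(f_{i+1}\neq f_i)\leq K2^{-i}\eps_1.\]
By the Borel--Cantelli lemma, $f_i(y)$ is eventually constant for almost every $y$. The limit $\tilde f$ satisfies $\nu(\tilde f\neq f_i)\leq2^{-i}/(20|S|)$. Since $D_{\tilde f}(y)=D_{f_i}(y)$ when the two maps agree on $Sy$, we have $\nu(D_{\tilde f}>A^ir)\leq2^{-i}(\eps_1+1/20)\leq2^{-i}$. Finally
\[E(\tilde f)^2\leq r^{2q}\Big(1+\sum_{i\geq0}A^{2q(i+1)}2^{-i}\Big)\leq7r^{2q}.\qedhere\]
\end{proof}

We will apply this correction infinitely many times, and each time it may change the map on a set of definite measure. The following lemma will ensure convergence nevertheless.

\begin{lem}\label{lem:compare}
Let $(Y,\nu)$ be ergodic and let $f,f':Y\to M$ be measurable. If $\nu(d(f,f')\leq t)\geq1/2$, then
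\[\rho(f,f')\leq2t^q+\frac3\kappa\big(E(f)+E(f')\big).\]
\end{lem}
\begin{proof}
Put $u:=d(f,f')^q$. Since $d^q$ is a metric for which $s$ and $s^{-1}$ are $L^q$-Lipschitz,
\[|u\circ s-u|\leq(L^q-1)u+D_f^q+D_{f'}^q.\]
The function $v:=\max(u-t^q,0)$ vanishes on half of the space, so $\|v\|_2^2\leq2\Var(v)$ by the Cauchy--Schwarz inequality. Moreover $|v\circ s-v|\leq|u\circ s-u|$. By \eqref{eq:poincare} and the choice of $q$,
\[\|u\|_2\leq t^q+\|v\|_2\leq t^q+\frac{\sqrt2}4\|u\|_2+\frac{\sqrt2}\kappa\big(E(f)+E(f')\big),\]
and we solve for $\|u\|_2$.
\end{proof}

\subsection{Small errors}

We now use the differentiability of the action to halve the defect.

\begin{prop}\label{prop:halve}
For every compact $Q\subset M$ there is $B\geq1$ with the following property. If $(Y,\nu)$ is ergodic and $f:Y\to M$ satisfies $\nu(f^{-1}(Q))\geq1/2$ and $E(f)\leq1/B$, then there is $f':Y\to M$ with
\[E(f')\leq E(f)/2\quad\text{ and }\quad\rho(f,f')\leq BE(f).\]
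\end{prop}

To take differences of points, we embed $M$ as a closed smooth submanifold of some $\br^N$, and we fix a smooth retraction $\Pi$ of an open neighborhood onto $M$. Suppose that $r_n\to0$ and that $z_n,z_n'\in M$ both converge to $z$ along $\ul$. Then $v=\lim_\ul(z_n-z_n')/r_n$ exists if and only if $\lim_\ul d(z_n,z_n')/r_n$ is finite. In this case $v\in T_zM$ and
\begin{equation}\label{eq:calculus}
\|v\|=\lim_\ul\frac{d(z_n,z_n')}{r_n},\qquad\lim_\ul\frac{\gamma z_n-\gamma z_n'}{r_n}=T_z\gamma(v),
\end{equation}
where the norm is the Riemannian one and $T_z\gamma$ is the derivative. These facts are checked in a chart around $z$, using that $\gamma$ is $C^1$.

\begin{proof}[Proof of Proposition \ref{prop:halve}]
Suppose that for each $n$ the statement with $B=n$ fails for some $f_n:Y_n\to M$. Then $0<E(f_n)\leq1/n$. Define $r_n\to0$ by $r_n^q=E(f_n)/\sqrt{\eps_1}$, so that $\nu_n(D_{f_n}>r_n)\leq\eps_1$ by Markov's inequality. Let $\ph_n$ be the map obtained from $f_n$ and $r_n$ by Proposition \ref{prop:tails}. By \eqref{eq:tails}, the function $\Theta:=\lim_\ul D_{\ph_n}/r_n$ satisfies $\nu_\ul(\Theta>A^i)\leq2^{-i}$. So $\Theta$ is finite almost everywhere and $\log^+\Theta$ is integrable.

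Consider the set of $y=[y_n]_\ul$ for which the Riemannian distance from $\ph_n(y_n)$ to a base point has a finite limit along $\ul$. It is measurable, and it is invariant up to a null set because $\lim_\ul D_{\ph_n}=0$ almost everywhere. It contains $[\ph_n^{-1}(Q)]_\ul$, which has positive measure. Since $Y_\ul$ is ergodic, the set is conull. Closed balls of $M$ are compact, so
\[x:=\lim_\ul\ph_n:Y_\ul\to M\]
is defined almost everywhere, and it is equivariant.

Since the action is Lipschitz and $\Theta$ is finite almost everywhere, the limit
\[b(\gamma,y):=\lim_\ul\frac{\gamma\ph_n(y_n)-\ph_n(\gamma y_n)}{r_n}\in T_{x(\gamma y)}M\]
exists for all $\gamma$ and almost all $y$, and $\|b(s,y)\|\leq\Theta(y)$ for $s\in S$. By \eqref{eq:calculus},
\[b(\gamma_1\gamma_2,y)=T_{x(\gamma_2y)}\gamma_1\big(b(\gamma_2,y)\big)+b(\gamma_1,\gamma_2y).\]
Hence the affine maps
\[\alpha(\gamma,y):T_{x(y)}M\to T_{x(\gamma y)}M,\qquad v\mapsto T_{x(y)}\gamma(v)+b(\gamma,y)\]
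form a cocycle. In a Borel orthonormal frame of $TM$ it takes values in $\Aff(\br^{\dim M})$, and $\|\alpha(s,y)\|\leq1+L+\Theta(y)$ for $s\in S$. By the cocycle identity, $\alpha$ is integrable. Proposition \ref{prop:section} gives a measurable field of vectors $v(y)\in T_{x(y)}M\subset\br^N$ such that
\begin{equation}\label{eq:section}
v(sy)=T_{x(y)}s\big(v(y)\big)+b(s,y).
\end{equation}

Let $v_n:Y_n\to\br^N$ be a lift of $v$. Put $h_n:=\Pi(\ph_n+r_nv_n)$ where this is defined, and $h_n:=\ph_n$ elsewhere. The derivative of $\Pi$ is the identity on vectors tangent to $M$, so $\lim_\ul(h_n-\ph_n)/r_n=v$ almost everywhere. By \eqref{eq:calculus} and \eqref{eq:section},
\[\lim_\ul\frac{sh_n(y_n)-h_n(sy_n)}{r_n}=T_{x(y)}s\big(v(y)\big)+b(s,y)-v(sy)=0.\]
Therefore $\lim_\ul D_{h_n}/r_n=0$ and $\lim_\ul d(h_n,\ph_n)/r_n=\|v\|$ almost everywhere.

Choose $\tau>0$ with $3\tau^q\leq\sqrt{\eps_1}/2$, and $t>0$ with $\nu_\ul(\|v\|\geq t)<1/10$. By \eqref{eq:tails}, for $\ul$-almost every $n$,
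\[\nu_n(D_{h_n}>\tau r_n)\leq\eps_1\quad\text{ and }\quad\nu_n\big(d(h_n,\ph_n)>tr_n\big)\leq1/10.\]
For these $n$, let $f_n'$ be obtained from $h_n$ and $\tau r_n$ by Proposition \ref{prop:tails}. Then $E(f_n')\leq3\tau^qr_n^q\leq E(f_n)/2$. Moreover $d(f_n,f_n')\leq tr_n$ outside a set of measure at most $1/20+1/10+1/20$. Lemma \ref{lem:compare} gives
\[\rho(f_n,f_n')\leq\Big(\frac{2t^q}{\sqrt{\eps_1}}+\frac5\kappa\Big)E(f_n).\]
The constant does not depend on $n$, so for large $n$ this contradicts the choice of $f_n$.
\end{proof}

\subsection{The stability theorem}

\begin{proof}[Proof of Theorem \ref{thmb}]
Let $Q'$ be the compact set of points at distance at most $1/2$ from $Q$, and let $B$ be given by Proposition \ref{prop:halve} for $Q'$. We take $p:=2q$, $\delta:=(8B)^{-2}$ and $C:=4B^2$. The hypothesis then reads $\sqrt\eps=E(f)\leq1/(8B)$.

We construct maps $f=f_0,f_1,\ldots$ with
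\[E(f_j)\leq2^{-j}E(f),\qquad\rho(f_j,f_{j+1})\leq2^{-j}BE(f).\]
Once $f_0,\ldots,f_j$ are constructed, we have $\rho(f,f_j)\leq2BE(f)\leq1/4$. Hence $\nu(d(f,f_j)>1/2)\leq2^{2q}/16\leq1/4$, and so $\nu(f_j^{-1}(Q'))\geq1/2$. Proposition \ref{prop:halve} now provides $f_{j+1}$.

The series $\sum_jd(f_j,f_{j+1})^q$ and $\sum_jD_{f_j}^q$ converge almost everywhere. So $f_j$ converges almost everywhere to a map $f'$ with $D_{f'}=0$, that is, to an equivariant map. Finally $\rho(f,f')\leq2BE(f)$, which is the required bound.
\end{proof}

\begin{exm}
Property (T) alone does not suffice. For $m\geq3$, let the Kazhdan group $\bz^m\rtimes\SL_m(\bz)$ act on $M=\bt^m$ through $\SL_m(\bz)$, and on $Y_n=\bt^m$ by $(v,g)y=gy+v/n$. The defect of the identity map $Y_n\to M$ tends to $0$ uniformly. An equivariant map $Y_n\to M$ is invariant under the translations by $\frac1n\bz^m$, and for $n\geq2$ one of these moves every point by at least $1/3$. So such a map cannot be within $1/7$ of the identity on more than half of $Y_n$.
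\end{exm}

\section{Weak containment rigidity}

In this section we prove the remaining results of the introduction. Throughout, $\Gamma$ is a higher rank lattice.

\subsection{Smooth factors of ultraproducts}

\begin{thm}\label{thm:lift}
Let $M$ be a $\Gamma$-manifold and let $(Y_n)_n$ be ergodic pmp actions. Every equivariant measurable map $F:Y_\ul\to M$ has a lift $(f_n')_n$ such that $f_n'$ is equivariant for $\ul$-almost every $n$.
\end{thm}
\begin{proof}
Let $(f_n)_n$ be any lift. The action on $M$ is continuous, so $\lim_\ul D_{f_n}=0$ almost everywhere, and hence $\lim_\ul E(f_n)=0$. Choose a compact set $Q$ whose interior has $F_*\nu_\ul$-measure greater than $3/4$. Theorem \ref{thmb} applies to $f_n$ for $\ul$-almost every $n$. It gives equivariant maps $f_n'$ with $\lim_\ul\rho(f_n,f_n')=0$, so they also lift $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmc}]
If $(M,\mu)\prec Y$, Proposition \ref{prop:weakfact} gives an equivariant map with law $\mu$ from the ultrapower of $Y$ to $M$. By Theorem \ref{thm:lift} it lifts to equivariant maps $Y\to M$, whose laws converge to $\mu$ along $\ul$.

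Conversely, let $f_n:Y\to M$ be equivariant with $(f_n)_*\nu\to\mu$. These measures are tight, so $\lim_\ul f_n$ exists almost everywhere on the ultrapower. It is equivariant with law $\mu$, and Proposition \ref{prop:weakfact} applies.
\end{proof}

\begin{rmk}
Let $(\Gamma_n)_n$ be a chain of finite index subgroups. Carderi \cite{Ca} proved that the associated profinite action is weakly equivalent to the ultraproduct of the actions on $\Gamma/\Gamma_n$. Theorem \ref{thm:lift} therefore gives a closing lemma: if $(M,\mu)$ is ergodic and weakly contained in this profinite action, then $\mu$ is a weak limit of uniform measures on finite orbits in $M$.
\end{rmk}

\subsection{Tori and homogeneous spaces}

We start with the torus, where the answer can be made explicit. Let $O_N\subset\bt^m$ be the set of points of order exactly $N$. The sets $O_N$ are the finite orbits of $\SL_m(\bz)$, and the ergodic invariant probability measures are the Haar measure and the uniform measures on the $O_N$, see \cite{Bu}.

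\begin{prop}\label{prop:torus}
Let $m\geq3$ and let $Y$ be an ergodic pmp action of $\SL_m(\bz)$. Then $\bt^m\prec Y$ if and only if $\bt^m$ is a factor of $Y$, or $O_N$ is a factor of $Y$ for infinitely many $N$.
\end{prop}
\begin{proof}
If neither holds, the equivariant maps $Y\to\bt^m$ have only finitely many possible laws, all atomic, so $\bt^m\not\prec Y$ by Theorem \ref{thmc}. For the converse, by the same theorem, it is enough to see that $O_N$ equidistributes as $N\to\infty$. By M\"obius inversion, the sum over $O_N$ of the character indexed by $k\in\bz^m\setminus\{0\}$ has modulus at most $\sum_{j\mid k}j^m$. This does not depend on $N$, while $|O_N|\to\infty$.
\end{proof}

In particular $\bt^m$ is weakly contained in the action on the profinite completion, of which it is not a factor. So weak mixing cannot be replaced by ergodicity in Theorem \ref{thma}(2).

From now on, $\Gamma$ is a lattice in a simple higher rank group $G$ with Lie algebra $\fg$. For every lattice $\Lambda$, a right invariant metric on $G$ descends to $G/\Lambda$ and makes it a $\Gamma$-manifold, since the derivative of $\gamma$ has norm $\|\Ad\gamma\|$. We need the following theorem.

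\begin{thm}[Benoist--Quint, \cite{BQ}]\label{thm:BQ}
Let $H$ be a real Lie group and let $\Lambda$ be a lattice in $H$. Let $\Delta<H$ be a finitely generated subgroup such that the Zariski closure of $\Ad\Delta$ is Zariski connected and semisimple, without compact factors. Then every ergodic $\Delta$-invariant probability measure on $H/\Lambda$ is concentrated on a single orbit of its stabilizer in $H$.
\end{thm}

The next lemma is known, and can also be derived from Ratner's theorem as in \cite{Wi}. We include the short deduction.

\begin{lem}\label{lem:homog}
Let $\Lambda$ and $\Lambda'$ be lattices in $G$.
\begin{enumerate}
\item An ergodic $\Gamma$-invariant probability measure on $G/\Lambda$ is either the Haar measure or uniform on a finite orbit. In the second case $\Gamma$ is commensurable with a conjugate of $\Lambda$.
\item Every $\Gamma$-equivariant measure preserving map $f:G/\Lambda'\to G/\Lambda$ is almost everywhere of the form $g\Lambda'\mapsto ga\Lambda$, where $a^{-1}\Lambda'a\subset\Lambda$.
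\end{enumerate}
\end{lem}
\begin{proof}
By the Borel density theorem, Theorem \ref{thm:BQ} applies to $\Gamma<G$ and to the diagonal copy of $\Gamma$ in $G\times G$. In both cases, the Lie algebra of the stabilizer of an invariant measure is invariant under $\Gamma$, and hence under $G$.

$(1)$ This Lie algebra is an ideal of $\fg$, so the stabilizer is either $G$ or discrete. In the latter case the measure is atomic, hence uniform on a finite orbit $\Gamma g\Lambda$. Then $\Gamma\cap g\Lambda g^{-1}$ has finite index in $\Gamma$. It is therefore a lattice, and it also has finite index in $g\Lambda g^{-1}$.

$(2)$ The graph of $f$ carries an ergodic invariant measure on $G/\Lambda'\times G/\Lambda$. Let $\fl\subset\fg\oplus\fg$ be the Lie algebra of its stabilizer. Both projections of $\fl$ are ideals. They are non-zero because the marginals have no atoms, so both are equal to $\fg$. The intersection of $\fl$ with $0\oplus\fg$ is an ideal too, and it is zero because a measure on a graph is not invariant under $\{e\}\times G$. So $\fl$ is the graph of an automorphism $\sigma$ of $\fg$ which commutes with the adjoint action. Then $[\sigma u,\sigma v]=\sigma[u,v]=[u,\sigma v]$ for all $u,v$, so $\sigma$ is the identity.

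As $G$ is connected, $f$ commutes almost everywhere with every element of $G$. Hence $g\mapsto g^{-1}f(g\Lambda')$ is almost everywhere equal to a constant $a\Lambda$, and this point is fixed by $\Lambda'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thma}]
Suppose that $Y$ is ergodic and $G/\Lambda\prec Y$. By Theorem \ref{thmc}, the Haar measure is a weak limit of laws of equivariant maps $Y\to G/\Lambda$, and these laws are ergodic. In case (1), each of them is the Haar measure by Lemma \ref{lem:homog}.

If $Y$ is weakly mixing, it has no non-trivial finite factor, so each law is the Haar measure or a Dirac mass. The Haar measure is not a limit of Dirac masses, so it occurs among the laws. The statement about $\bt^m$ follows from Proposition \ref{prop:torus}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{crla}]
The action on $G/\Lambda'$ is mixing. By Theorem \ref{thma}(2), it weakly contains $G/\Lambda$ if and only if it has $G/\Lambda$ as a factor. By Lemma \ref{lem:homog}(2), this happens exactly when $\Lambda$ contains a conjugate of $\Lambda'$. If the actions are weakly equivalent, the two lattices therefore have the same covolume, and the inclusion is an equality.
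\end{proof}

\subsection{Generic actions and algebraic closure}

\begin{proof}[Proof of Corollary \ref{crlb}]
Let $a$ be an ergodic action on $[0,1]$ with a factor map $f$ onto $G/\Lambda$, and let $a_n\to a$ be ergodic actions. Then $f\circ a_n(s)\to f\circ a(s)=s\circ f$ in measure for every $s\in S$. So for large $n$, Theorem \ref{thmb} applies to $f$ and the action $a_n$, and gives an $a_n$-equivariant map to $G/\Lambda$. Its law is the Haar measure by Lemma \ref{lem:homog}(1). Thus the set is open.

If $a$ is any ergodic action, then its product with the mixing action $G/\Lambda$ is ergodic, has $G/\Lambda$ as a factor and weakly contains $a$. By \cite[Proposition 10.1]{Ke}, $a$ is a limit of actions isomorphic to this product. Thus the set is dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{crlc}]
Put $X:=G/\Lambda$. By Lemma \ref{lem:homog}(2) and comparison of covolumes, the factor maps $X\to X$ are the right translations by elements of the normalizer $N_G(\Lambda)$. This normalizer is discrete by Borel density, so it contains $\Lambda$ with finite index. Hence there are finitely many factor maps $X\to X$.

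An equivariant embedding of the measure algebra of $X$ into that of its ultrapower $X_\ul$ is induced by a factor map $X_\ul\to X$. By Theorem \ref{thm:lift}, this map lifts to equivariant maps $f_n:X\to X$. Their laws are the Haar measure or Dirac masses, and they converge to the Haar measure along $\ul$. So $\ul$-almost every $f_n$ is a factor map, and by finiteness $\ul$-almost all of them coincide. There are thus only finitely many such embeddings.

The measure algebra of $X_\ul$ is an $\aleph_1$-saturated elementary extension of the separable measure algebra of $X$. So each realization in $X_\ul$ of the type of a set $A\subset X$ over the empty set is the image of $A$ under one of these embeddings. The type has finitely many realizations in an $\aleph_1$-saturated model, hence $A$ is algebraic. The distal factor of $X$ is trivial because $X$ is mixing.
\end{proof}

\end{document}
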